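\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{fact}[thm]{Fact}

\begin{document}
\title{Determinantal Curves and Stable Normal Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\em 2020 Mathematics Subject Classification:} Primary 14M12, 14H50; Secondary 14H60, 14H51, 13C40

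\section{Introduction}

By the Hilbert-Burch theorem, the standard determinantal curves in $\PP^3$ are exactly the arithmetically Cohen-Macaulay (ACM) curves. Their Hilbert functions and their families have been understood since the work of Gruson and Peskine \cite{GP} and Ellingsrud \cite{ellingsrud}. A basic question about them has nevertheless remained open: for which families is the normal bundle of the general curve stable?

There is one evident obstruction. Let $C\subset\PP^3$ be a smooth curve of degree $d$ and genus $g$, and let $s$ be the least degree of a surface containing it. The differential of the equation of such a surface is a nonzero map $N_C\to\cO_C(s)$. Since $N_C$ has slope $2d+g-1$, it can be stable only if $g<d(s-2)+1$. The expectation that there is no other obstruction goes back to Hartshorne.

\bigskip

\noindent{\bf Conjecture} (\cite{hartshorne}; cf.\ \cite{ellia98}, \cite{chiodera})\ \ {\em A sufficiently general smooth space curve of genus $g\ge2$ with $g<d(s-2)+1$ has stable normal bundle.}

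\bigskip

For ACM curves the meaning of ``general'' is unambiguous, since those with a given Hilbert function form an irreducible family. Individual families were treated by Ellia \cite{ellia83}, Newstead \cite{newstead} and Ballico and Ellia \cite{BE}. Ellia \cite{ellia98} approached the problem through double structures, and Chiodera \cite{chiodera} obtained partial results for ACM curves. Kleppe and Mir\'o-Roig \cite{KM} proved (semi)stability results for determinantal varieties defined by matrices of linear forms.

The two main general tools reach very few ACM curves. Coskun, Larson and Vogt \cite{CLV} settled the question for Brill-Noether curves, but these satisfy $3g\le 4d-12$, whereas the genus of an ACM curve grows at least like $d^{3/2}$. The vanishing of $H^0(N_C(-2))$, used in \cite{EH}, implies semistability, but for an ACM curve it fails unless the matrix is linear.

In this paper we prove the conjecture for all ACM curves. Section 2 collects the facts about these curves that we need, and Section 3 contains the proof of the main result:

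\bigskip

\noindent{\bf Theorem}\ \ {\em Let $C\subset\PP^3_\CC$ be a general smooth ACM curve with a given Hilbert function, other than a twisted cubic. Then $N_C$ is stable if and only if $g<d(s-2)+1$, and semistable if and only if $g\le d(s-2)+1$.}

\bigskip

\noindent The twisted cubic is a true exception, its normal bundle being $\cO_{\PP^1}(5)^2$. In Section 4 we deduce the corresponding statement for determinantal schemes of codimension two in every $\PP^n$, as well as the following.

\bigskip

\noindent{\bf Corollary}\ \ {\em A general smooth ACM curve with $d\le s^2$ has stable normal bundle, unless it is a twisted cubic or a complete intersection of two surfaces of degree $s$.}

\bigskip

Our starting point is the description, due to Kreuzer, Migliore, Nagel and Peterson \cite{KMNP}, of a determinantal scheme as a divisor on a determinantal scheme $S$ of one dimension more. We move $C$ in its linear system on $S$ and differentiate a destabilizing subbundle. The idea of differentiating is that of Grauert and M\"ulich \cite{GM} and Barth \cite{barth}, and ordinarily it only bounds the instability. Two things make it exact here. The linear syzygies of $\cO_S(C)(-1)$ determine part of the derivative explicitly. Moreover, the derivative is made of maps from the Buchsbaum-Rim sheaf $\Omega_{\PP^3}(1)$ to a line bundle of degree $\le0$ on $C$, and we can classify these maps.

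\section{Preliminaries}

We work over $\CC$. Let $R=\CC[x_0,\dots,x_3]$ and $V=R_1$, and let $H$ denote the class of a plane section. Smooth curves are assumed connected. For a smooth curve $C$ we write $I_C$ for its homogeneous ideal, $s=s(C)$ for the initial degree of $I_C$, and
\[
\mu=\tfrac12\deg N_C=2d+g-1,\qquad \delta=sd-\mu=d(s-2)+1-g .
\]
Thus $N_C$ is stable if and only if all its line subbundles have degree $<\mu$. A form $F\in (I_C)_k$ gives a map $dF:N_C\to\cO_C(k)$.

Let $C$ be a smooth ACM curve, with minimal resolution
\begin{equation}\label{res}
0\to\bigoplus_{j=1}^{t}R(-b_j)\stackrel{\Phi}{\longrightarrow}\bigoplus_{i=1}^{t+1}R(-a_i)\to I_C\to0,
\end{equation}
where $s=a_1\le\dots\le a_{t+1}$ and $b_1\le\dots\le b_t$. Minimality gives $b_t>a_{t+1}$. The {\em $h$-vector} $h$ is the second difference of the Hilbert function of $R/I_C$. It satisfies $h(i)=i+1$ for $0\le i<s$, and
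\begin{equation}\label{num}
d=\sum h(i)\ge\binom{s+1}{2},\quad g-1=\sum(i-1)h(i),\quad \delta=\sum(s-1-i)h(i).
\end{equation}

\begin{fact}[\cite{ellingsrud}]\label{hilb}
The ACM curves with a given $h$-vector form a smooth irreducible open subset of the Hilbert scheme. It is dominated by the family of all homogeneous matrices with the degrees of $\Phi$.
\end{fact}

We denote by $\cH=\cH(h)$ the open subset of smooth curves, always assumed nonempty. ``General'' refers to a dense open subset of $\cH$. The next two lemmas are essentially known (cf.\ \cite{GP}, \cite{sauer}); we include the short proofs.

\begin{lemma}\label{decr}
For $C\in\cH$ we have $b_j>a_{j+2}$ for $1\le j\le t-1$. Consequently $h(i)=s$ for $s-1\le i<a_2$, and from there on $h$ decreases strictly until it reaches $0$. If $\sigma$ is the last index with $h(\sigma)\ne0$, then $I_C$ is generated in degrees $\le\sigma+1$.
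\end{lemma}

\begin{proof}
If $b_j\le a_{j+2}$, the first $j$ columns of $\Phi$ vanish outside the first $j+1$ rows. The maximal minors of this block generate an ideal of height $\le2$ containing the prime $I_C$. So they generate $I_C$, contradicting minimality. The rest follows from
\[
h(i-1)-h(i)=\#\{k: a_k\le i\}-\#\{k: b_k\le i\}-1\qquad (i\geq 0),
\]
which also gives $\sigma=b_t-2$.
\end{proof}

\begin{lemma}\label{surface}
\begin{enumerate}
\item[(a)] If an ACM curve $C$ lies on a smooth surface $S$ of degree $s=s(C)$, then $\cM=\cO_S(C-H)$ is $0$-regular. In particular $\cM$ and $\cO_S(C)$ are globally generated.
\item[(b)] A general $C\in\cH$ lies on a smooth surface of degree $s$.
\item[(c)] Suppose that $C\in\cH$ is general and $(I_C)_s$ has a basis $f_1,f_2$. Then the zero divisor of $df_1\wedge df_2:\det N_C\to\cO_C(2s)$ is reduced.
\end{enumerate}
\end{lemma}

\begin{proof}
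(a) By Serre duality on $S$, the groups $H^1(\cM(-1))$ and $H^2(\cM(-2))$ are dual to $H^1(\cI_C(s-2))=0$ and $H^0(\cI_C(s-1))=0$.

(b) The conditions in (b) and (c) are open, so we may take $\Phi$ general. It suffices to find one matrix with the degrees of $\Phi$ for which deleting the first row leaves a determinant defining a smooth surface. By Lemma~\ref{decr}, in this $t\times t$ matrix the entries on and above the subdiagonal have positive degree. We take these general and the others zero. By Bertini's theorem it is enough to show that, in the space of numerical matrices of this shape, the singular locus of $\{\det=0\}$ has codimension $\ge4$.

A matrix with exactly $k$ zeros on the subdiagonal is block triangular with $k+1$ diagonal blocks. The determinant of each block is linear in the upper right entry of that block, with nonzero coefficient. So at a singular point at least two blocks are singular, which gives codimension $\ge k+2$. This suffices unless $k=1$. In that case the cofactor of the vanishing subdiagonal entry must vanish too. This is a fourth condition, because the cofactor is linear in the $(1,t)$ entry with nonzero coefficient.

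(c) We may assume that $t\geq 2$ and that $S=\{f_1=0\}$ is smooth. On $S$ write $\Div(f_2)=C+C'$. The divisor in question is $C'|_C$. The linked curve $C'$ is defined by the maximal minors of the last $t-1$ rows of $\Phi$ \cite{PS}. Specialize these rows so that they have general forms $y_i$ on the diagonal, general forms $z_i$ on the superdiagonal, and zeros elsewhere. The minors $y_1\cdots y_{j-1}z_j\cdots z_{t-1}$ then define the reduced union of the curves $y_i=z_j=0$, $i\le j$. Hence $C'$ is reduced for general $\Phi$. By (a), a general member of $|C|$ meets $C'$ transversally.
\end{proof}

For a smooth curve $X$, let $\gamma_r(X)$ be the least degree of a line bundle with at least $r+1$ independent sections. Then $\gamma_0=0$ and $\gamma_{r+1}\ge\gamma_r+1$, and in a smooth family $\gamma_r$ can only drop under specialization. A smooth plane curve $D$ of degree $s$ has gonality at least $s-1$, so
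\begin{equation}\label{plane}
\gamma_j(D)\ge s+j-2\qquad(j\ge1).
\end{equation}

Finally, let
\[
\cB=\ker\bigl(V\otimes\cO_{\PP^3}\to\cO_{\PP^3}(1)\bigr)=\Omega_{\PP^3}(1).
\]
In the terminology of \cite{KMNP} this is the first Buchsbaum-Rim sheaf of the row $(x_0,\dots,x_3)$. Its fibre at $p$ is the space of linear forms vanishing at $p$. The bundle $\cB(1)$ is generated by the Koszul relations $x\otimes y-y\otimes x$. Hence a nonzero $q\in V^*$ defines a map $q:\cB\to\cO_{\PP^3}$ whose image is the ideal sheaf of the point $[q]$.

\begin{definition}\label{defT}
A smooth nondegenerate curve $C$ has {\em property} (T) if $\gamma_1(C)\ge3$ and every map from $\cB|_C$ to a line bundle $\Lambda$ of degree $\le0$ has the form $\theta\cdot q$, where $q\in V^*$ and $\theta$ is a rational section of $\Lambda$.
\end{definition}

\begin{remark}\label{theta}
Suppose that (T) holds and $\theta\cdot q\ne0$. Counting multiplicities, $\theta$ has at most one pole, located at $[q]$. Since $\deg\Lambda\le0$, it has at most one zero. The quotient of two such sections is a rational function of degree $\le2$, hence a constant. So if $\Hom(\cB|_C,\Lambda)\neq0$, then $\Lambda$ determines $\theta$ up to a scalar, and this one $\theta$ serves for all maps $\cB|_C\to\Lambda$.
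\end{remark}

\section{Stability of the Normal Bundle}

We first show that general ACM curves in the range of the conjecture have property (T). For this we need a bound on linear series. The gonality of general ACM curves is studied in depth in \cite{HS}. We need instead a statement about series of dimension four, and it follows from a standard kind of degeneration.

\begin{lemma}\label{degen}
Let $C_1,C_2$ be smooth curves on a smooth projective surface $S$, meeting transversally in $n>0$ points. Assume that $|C_1+C_2|$ is base point free. Then for $r\geq1$ a general $C\in|C_1+C_2|$ satisfies
\[
\gamma_r(C)\ge\min\Bigl\{\gamma_r(C_1)+\gamma_r(C_2),\ \ n+\min_{i+j=r-1}\bigl(\gamma_i(C_1)+\gamma_j(C_2)\bigr)\Bigr\}.
\]
\end{lemma}

\begin{proof}
Take a general pencil through $X=C_1\cup C_2$, and let $k$ be the value of $\gamma_r$ on its geometric generic member. After a finite base change we obtain a family $\mathcal X$ over a discrete valuation ring, with special fibre $X$, and an effective divisor of degree $k$ with $h^0\ge r+1$ on the generic fibre. The surface $\mathcal X$ is normal, since its generic fibre is smooth and $X$ is reduced. Let $\cL$ be the reflexive sheaf associated to the closure of this divisor. Then $\cL|_X$ is torsion-free of rank one and has at least $r+1$ sections. One of these sections is nonzero on both components. Choose a subspace $P\subset H^0(\cL|_X)$ of dimension $r+1$ containing it.

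Suppose that $\cL|_X$ fails to be invertible at exactly $e$ nodes. Then it is the direct image of a line bundle on the normalization of $X$ at these nodes. If $k_1,k_2$ are the degrees of that bundle on $C_1,C_2$, constancy of the Euler characteristic gives $k=k_1+k_2+e$.

If $P$ restricts injectively to both components, then $k\ge\gamma_r(C_1)+\gamma_r(C_2)$. Otherwise, say, the restriction to $C_2$ has a kernel of dimension $i+1\ge1$ and an image of dimension $j+1\ge1$, where $i+j=r-1$. Then $k_2\ge\gamma_j(C_2)$. The sections in the kernel vanish on $C_1$ at the remaining $n-e$ nodes, so $k_1\ge n-e+\gamma_i(C_1)$. Adding gives the claim.
\end{proof}

\begin{prop}\label{series}
A general $C\in\cH$ satisfies $\gamma_4(C)>d$. If $s\ge3$, it also satisfies $\gamma_1(C)\ge s$.
\end{prop}

\begin{proof}
We use induction on $d$. The statement is clear for a line, so assume that $C$ is not a line. Choose a smooth surface $S\supset C$ of degree $s$. The bundle $\cO_S(C-H)$ is nontrivial and globally generated. A general $C_1\in|C-H|$ is therefore nonsingular. It is ACM, hence connected. Moreover $s(C_1)\ge s-1$, and so $d_1=\deg C_1=d-s\ge\binom s2$.

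We may assume that $C_1$ is general in its own family $\cH_1$. Indeed, the pairs consisting of a curve in $\cH_1$ and a surface of degree $s$ containing it form a projective bundle over $\cH_1$, and the surface is smooth on a nonempty open subset. For every pair $(C_1,S)$ in this subset, the members of $|C_1+H|$ are ACM with $h$-vector $h$. This system is base point free by Lemma~\ref{surface}(a).

Now apply Lemma~\ref{degen} to $C_1$ and a general plane section $D$ of $S$, with $n=d_1$. For $r=1$ and $s\ge3$ it gives $\gamma_1(C)\ge\min\{s,d_1\}=s$.

Let $r=4$. By induction and (\ref{plane}), $\gamma_4(C_1)+\gamma_4(D)>d_1+s=d$. If $i+j=3$ and $j\ge1$, then $\gamma_i(C_1)+\gamma_j(D)\ge i+s+j-2=s+1$. So we are done if $\gamma_3(C_1)\ge s+1$. Since $\gamma_3\ge\gamma_1+2$, it suffices that $\gamma_1(C_1)\ge s-1$. This is trivial for $s\le2$, and it holds by induction for $s\ge4$. For $s=3$ it holds unless $C_1$ is rational, and hence a twisted cubic. In that case $(d,g)=(6,3)$, and $\gamma_4(C)=7$ by Riemann-Roch.
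\end{proof}

\begin{prop}\label{propT}
Assume that $s\ge3$, $\delta>0$ and $(d,g)\ne(6,3)$. Then a general $C\in\cH$ has property {\rm (T)}.
\end{prop}

\begin{proof}
We have $\gamma_1(C)\ge3$ by Proposition~\ref{series}. Let $v:\cB|_C\to\Lambda$ be nonzero, with $\deg\Lambda\le0$. At the generic point of $C$, extend $v$ to $V\otimes\cO_C$. This assigns to each linear form $x$ a rational section $v_x$ of $\Lambda$. We are free to replace all $v_x$ by $v_x+\eta x$, for a rational section $\eta$ of $\Lambda(-1)$. Applying $v$ to the Koszul relations gives a linear map
\[
\textstyle\bigwedge^2V\to H^0(\Lambda(1)),\qquad x\wedge y\mapsto v_xy-v_yx .
\]
By Proposition~\ref{series} the target has dimension $\le4$, so the kernel contains a pencil. A line in $\PP(\bigwedge^2V)$ is contained in the Pl\"ucker quadric, or is secant to it, or is tangent to it. Accordingly, in suitable coordinates $x,y,z,w$, the pencil is spanned by $x\wedge y$ and one of
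\[
x\wedge z,\qquad z\wedge w,\qquad x\wedge z+y\wedge w .
\]
Normalize so that $v_x=0$. Then $v_y=0$ as well. In the first case also $v_z=0$, and $v$ has the required form, with $\theta=v_w$.

In the other two cases $(v_z,v_w)$ equals $\rho\cdot(z,w)$, respectively $\rho\cdot(y,-x)$, for a nonzero rational section $\rho$ of $\Lambda(-1)$. The image of $\bigwedge^2V$ is then $\rho$ times the space of quadrics in the ideal
\[
(xz,xw,yz,yw),\qquad\hbox{respectively}\qquad(x^2,xy,y^2,xz+yw).
\]
Let $\Gamma$ be the scheme defined by this ideal. It is a pair of skew lines, or a double line on a smooth quadric. The poles of $\rho$ are bounded by $C\cap\Gamma$, and $\deg\Lambda(-1)\le-d$. Hence
\begin{equation}\label{long}
\deg(C\cap\Gamma)\ge d .
\end{equation}
We show that this is impossible. If $\ell_1,\ell_2$ are the (possibly equal) lines of $\Gamma$, then $\deg(C\cap\Gamma)\le\deg(C\cap\ell_1)+\deg(C\cap\ell_2)$. Each term is at most $\sigma+1$ by Lemma~\ref{decr}.

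Suppose that $s\ge4$. Then $h$ begins $1,2,3,4$, and $h(i)\ge2$ for $1\le i<\sigma$. So $d-2(\sigma+1)=\sum_{i=0}^\sigma(h(i)-2)\ge1$, contradicting (\ref{long}).

Suppose that $s=3$. Then $\delta=4-h(3)-2h(4)-\cdots$ is positive, so Lemma~\ref{decr} gives $h=(1,2,3,d-6)$ with $d\in\{7,8,9\}$. Every line meets $C$ in degree $\le4$, which excludes $d=9$. Let $S$ be a smooth cubic containing $C$. A $4$-secant line lies on every cubic through $C$, so it is a fixed component of $|3H-C|$ on $S$. If $d=7$, this system is a pencil of curves of degree $2$. It has no fixed line, because lines on $S$ do not move. Thus $\deg(C\cap\Gamma)\le6$.

If $d=8$, the system consists of a single line $\ell$, which by Lemma~\ref{surface}(c) meets $C$ transversally in four points. Then (\ref{long}) forces $\Gamma$ to be the double of $\ell$ on a smooth quadric $Q$ which is tangent to $C$ at these four points. On $S$ write $Q|_S=\ell+G$. The curve $G$ passes through the four points. It does not contain $\ell$: otherwise $Q$ and $S$ would be tangent along $\ell$, whereas $\ell$ has different self-intersections on them. This contradicts $G\cdot\ell=3$.
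\end{proof}

We come to the central step. Let $C$ be a smooth curve on a smooth surface $S$. We say that a line subbundle $\cA\subset N_C$ {\em moves with $C$ on $S$} if it extends to a holomorphic family of line subbundles $\cA_{C'}\subset N_{C'}$, for $C'$ in an analytic neighbourhood of $C$ in the linear system $|C|$.

\begin{thm}\label{move}
Let $C$ be a smooth ACM curve with property {\rm (T)}, lying on a smooth surface $S=\{f=0\}$ of degree $s=s(C)$. Let $\cA\subset N_C$ be a line subbundle of degree $\ge\mu$ which moves with $C$ on $S$, and assume that $df|_{\cA}\ne0$. Put $\Lambda=\cA^{-1}\otimes N_C/\cA$.

Then $\Hom(\cB|_C,\Lambda)\ne0$. If $\theta$ is the rational section of $\Lambda$ given by Remark~\ref{theta}, there is a nonzero form $F\in(I_C)_s$ such that $dF|_{\cA}=0$ and
\[
\overline{dF}\circ\theta=-df|_{\cA},
\]
where $\overline{dF}:N_C/\cA\to\cO_C(s)$ is induced by $dF$.
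\end{thm}

\begin{proof}
{\em Step 1: a model for the normal bundle.} Write $\cO=\cO_{\PP^3}$. Let $\cM=\cO_S(C-H)$ and $W=H^0(\cM)$, and define $\cK$ by
\[
0\to\cK\stackrel{\iota}{\longrightarrow}W\otimes\cO(1)\to\cO_S(C)\to0 .
\]
It is a vector bundle on $\PP^3$. It is $0$-regular, because $\cM$ is $0$-regular and $W=H^0(\cM)$. So $\cK$ is globally generated, and $U=V\otimes W$ maps onto $H^0(\cO_S(C))$. Each $u\in U$ with nonzero image defines a curve $C_u\in|C|$; we consider only those $u$ for which $C_u$ is smooth. Since $f$ annihilates the cokernel of $\iota$, there is a regular map
\[
j_u=(-\iota^{-1}(fu),\,f):\ \cO(-s)\to\cK\oplus\cO .
\]

Locally along $S$, choose a frame $e_1,\dots,e_m$ of $W\otimes\cO(1)$ such that $e_1,\dots,e_{m-1},fe_m$ is a frame of $\cK$. If $u=\sum u_ie_i$, then $C_u$ has ideal $(f,u_m)$, and
\[
j_u=(-fu_1,\dots,-fu_{m-1},-u_m;\,f).
\]
Thus $j_u$ vanishes on $C_u$. Its differential identifies $N_{C_u}(-s)$ with the subbundle $E_u\subset(\cK\oplus\cO)|_{C_u}$ whose fibre at $p$ is
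\begin{equation}\label{fibre}
E_{u,p}=\{(\kappa,\lambda)\in\cK|_p\oplus\CC:\ \iota(\kappa)+\lambda u(p)=0\}.
\end{equation}
Under this identification, any map $\Psi:\cK\oplus\cO\to\cO$ restricts on $E_u$ to the differential of the form $\Psi\circ j_u\in(I_{C_u})_s$. In particular the second projection restricts to $df$.

\medskip

{\em Step 2: the derivative of $\cA$.} Fix $u$ with $C_u=C$. For $p\in C$, the elements $w\in U$ with $w(p)=0$ form the fibre at $p$ of $\cB\otimes W$. For small such $w$, the curve $C_{u+w}$ passes through $p$, and $E_{u+w,p}=E_{u,p}$ by (\ref{fibre}). The fibre of $\cA_{C_{u+w}}(-s)$ at $p$ is thus a line in $E_{u,p}$, depending holomorphically on $(p,w)$. Differentiating with respect to $w$ at $w=0$ gives a holomorphic, hence algebraic, map of vector bundles
\[
\xi:\ \cB|_C\otimes W\to\Lambda .
\]

Some values of $\xi$ can be computed. Let $k\in H^0(\cK)$ and $\lambda\in\CC$ be such that $e=(k(p),\lambda)$ lies in $E_{u,p}$. Then $w=\iota(k)+\lambda u$ vanishes at $p$. For small $\tau$, the element $u+\tau w$ defines the same curve $C$, and therefore the same subbundle of $N_C$. Only the identification of Step 1 changes: we have $j_{u+\tau w}=g_\tau\circ j_u$, where
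\[
g_\tau(\kappa',\lambda')=\bigl((1+\tau\lambda)\kappa'-\tau\lambda'k,\ \lambda'\bigr).
\]
Let $a=(\kappa',\lambda')$ lie in the fibre of $\cA(-s)$ at $p$, so that $\lambda'=df(a)$. The derivative of $g_\tau(a)$ at $\tau=0$ is $\lambda a-df(a)\,e$. Writing $\bar e$ for the class of $e$ modulo $\cA(-s)$, we obtain
\begin{equation}\label{key}
\xi_p\bigl(\iota(k)+\lambda u\bigr)(a)=-df(a)\,\bar e .
\end{equation}
Every $e\in E_{u,p}$ occurs here, since $\cK$ is globally generated. As $df|_{\cA}\ne0$, it follows that $\xi\ne0$.

\medskip

{\em Step 3: construction of $F$.} We have $\deg\Lambda=2\mu-2\deg\cA\le0$. By (T) and Remark~\ref{theta}, $\xi=\theta\cdot\Xi$ for a linear functional $\Xi\in U^*$.

Let $\cK'$ be the kernel of the evaluation map $H^0(\cK)\otimes\cO\to\cK$. Taking $e=0$ in (\ref{key}), we see that the map $\cK'\to\cO$ induced by $k\mapsto\Xi(\iota(k))$ vanishes along $C$. Since $\cK$ is $0$-regular, $\cK'$ is $1$-regular, so $\cK'(1)$ is globally generated. Its sections are sent to linear forms vanishing on $C$, and these are zero. Hence the map $\cK'\to\cO$ is zero. In other words, there is a map $\chi:\cK\to\cO$ with $\chi(k)=\Xi(\iota(k))$ for all $k\in H^0(\cK)$.

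Put $\Psi=(\chi,\Xi(u)):\cK\oplus\cO\to\cO$ and $F=\Psi\circ j_u$. Then $\Xi(\iota(k)+\lambda u)=\Psi(e)=dF(e)$. At a general point $p$ of $C$, formula (\ref{key}) now reads
\[
dF(e)\,\theta(a)=-df(a)\,\bar e\qquad\hbox{for all }e\in E_{u,p}.
\]
This shows that $dF\ne0$ and that $dF$ vanishes on $\cA$. Applying $\overline{dF}$ to both sides and cancelling $dF(e)$ gives the asserted identity.
\end{proof}

\begin{thm}\label{main}
Let $C\in\cH$ be general, and let $S$ be a smooth surface of degree $s$ containing it.
\begin{enumerate}
\item[(a)] If $g<d(s-2)+1$ and $C$ is not a twisted cubic, then $N_C$ is stable.
\item[(b)] If $g=d(s-2)+1$, then $N_C$ is semistable but not stable.
\item[(c)] If $g>d(s-2)+1$, then $N_C$ is unstable, with Harder-Narasimhan filtration $N_{C/S}\subset N_C$.
\end{enumerate}
\end{thm}

\begin{proof}
In the sequence $0\to N_{C/S}\to N_C\to\cO_C(s)\to0$, the outer terms have degrees $\mu-\delta$ and $\mu+\delta$. This gives (b) and (c).

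Now let $\delta>0$. By (\ref{num}), the only case with $s\le2$ is the twisted cubic, so $s\ge3$. The smooth curves of degree $6$ and genus $3$ form an irreducible family, whose general member has stable normal bundle by \cite{ellia83} (see also \cite{CLV}). In all other cases Proposition~\ref{propT} applies. Let $\cH^\circ\subset\cH$ be a dense open subset on which (T) and the conclusions of Lemma~\ref{surface} hold.

Stability is an open condition. So if (a) fails, then every curve in $\cH^\circ$ has a line subbundle of degree $\ge\mu$ in its normal bundle. Such subbundles are parametrized by open subsets of countably many relative Quot schemes, and one of these must dominate $\cH^\circ$. By generic smoothness, it has a holomorphic section over a nonempty analytic open subset of $\cH^\circ$. Fix a curve $C$ in this subset, and let $\cA\subset N_C$ be the corresponding subbundle. Then $\cA$ moves with $C$ on {\em every} smooth surface of degree $s$ containing $C$. Consider the linear map
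\[
\alpha:(I_C)_s\to\Hom(\cA,\cO_C(s)),\qquad f\mapsto df|_{\cA}.
\]

The kernel of $\alpha$ has dimension at most one. Indeed, all nonzero forms in $(I_C)_s$ are irreducible. Two independent forms in the kernel would therefore define a complete intersection of degree $s^2$ which is nonreduced along $C$. This would give $2d\le s^2$, contradicting (\ref{num}).

Let $f\in(I_C)_s$ define a smooth surface $S$; such forms are dense in $(I_C)_s$. Then $\alpha(f)\ne0$, because $\deg N_{C/S}<\mu$. By Theorem~\ref{move}, the kernel of $\alpha$ is spanned by a nonzero form $F$. Let $Z$ be the zero divisor of $\overline{dF}$, and let $T$ be the zero divisor of $\alpha(f)$. The same theorem gives
\begin{equation}\label{TZ}
T=Z+\Div\theta .
\end{equation}
The right hand side does not depend on $f$. So $\alpha$ has rank one, and $f,F$ is a basis of $(I_C)_s$.

The zero divisor of $df\wedge dF$ is $T+Z$, and it has degree $2sd-2\mu=2\delta$. By Lemma~\ref{surface}(c) it is reduced, so $T$ and $Z$ are disjoint. By (\ref{TZ}) they are then the divisors of zeros and of poles of $\theta$. Each has degree at most one, so $\delta\le1$.

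On the other hand, let $h_0$ be the $h$-vector $(1,2,\dots,s,\dots,2,1)$ of a complete intersection of type $(s,s)$. It satisfies $\sum(s-1-i)h_0(i)=0$, so
\begin{equation}\label{compare}
\delta=\sum(i+1-s)\bigl(h_0(i)-h(i)\bigr).
\end{equation}
Since $\dim(I_C)_s=2$, we have $h(i)=h_0(i)$ for $i\le s$, and $h\le h_0$ by Lemma~\ref{decr}. Every nonzero term in (\ref{compare}) is therefore at least $2$. As $\delta>0$, we get $\delta\ge2$, a contradiction.
\end{proof}

\section{Applications and Examples}

We begin with a large range of families in which the numerical condition holds automatically.

\begin{cor}\label{small}
Let $C\in\cH$ be general, with $d\le s^2$. Then $N_C$ is stable, unless $C$ is a twisted cubic or a complete intersection of type $(s,s)$. This applies in particular whenever $\dim(I_C)_s\ge2$.
\end{cor}

\begin{proof}
If $h=h_0$, then $C$ is a complete intersection of type $(s,s)$. Otherwise, since $d\le s^2$, there is a first index $i_0\ge s$ with $h(i_0)<h_0(i_0)$. By Lemma~\ref{decr}, $h(i)\le h_0(i)$ for all $i\ge i_0$. Formula (\ref{compare}), which holds for every $h$, gives
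\[
\delta=\sum(i-i_0)\bigl(h_0(i)-h(i)\bigr)+(i_0+1-s)(s^2-d).
\]
All terms are nonnegative, and they cannot all vanish because $h\ne h_0$. So Theorem~\ref{main}(a) applies. The last assertion follows from B\'ezout's theorem.
\end{proof}

Next we pass to higher dimension. The degree of a sheaf on a projective variety is its degree on a general curve section, and stability means slope stability.

\begin{cor}\label{higher}
Let $a_i,b_j$ be the degrees in the resolution {\rm (\ref{res})} of a smooth ACM curve other than a twisted cubic. Let $X\subset\PP^n$, $n\ge3$, be defined by the maximal minors of a general matrix of forms of degrees $b_j-a_i$. Then the normal sheaf $N_X$ is stable if and only if
\[
\sum b_j^3-\sum a_i^3<3a_1\Bigl(\sum b_j^2-\sum a_i^2\Bigr),
\]
and it is semistable if and only if the weak inequality holds.
\end{cor}

\begin{proof}
By Fact~\ref{hilb}, the section of $X$ by a general $\PP^3$ is a general curve $C\in\cH$. In particular $X$ is integral and smooth along $C$, and $N_X|_C=N_C$. From (\ref{res}) one computes $2d=\sum b_j^2-\sum a_i^2$ and $6\mu=\sum b_j^3-\sum a_i^3$. So the inequality says that $\delta>0$.

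A rank one subsheaf of $N_X$ restricts to a subsheaf of $N_C$ of the same degree, for a general section $C$. Hence the (semi)stability of $N_C$ implies that of $N_X$. Conversely, an equation of $X$ of degree $a_1$ gives a nonzero map $N_X\to\cO_X(a_1)$, whose kernel has degree at least $\mu-\delta$.
\end{proof}

\begin{example}
Let $s=4$, so that $\delta=10-h(4)-2h(5)-3h(6)-\cdots$. Every $h$-vector of the shape described in Lemma~\ref{decr} occurs \cite{GP}. Hence exactly ten families have a general member with stable normal bundle, namely those with $(d,g)$ equal to
\begin{gather*}
(10,11),\ (11,14),\ (12,17),\ (13,20),\ (13,21),\\
(14,23),\ (14,24),\ (15,27),\ (15,28),\ (16,31).
\end{gather*}
For $(16,33)$ and $(17,35)$ the normal bundle is strictly semistable. In all other families with $s=4$ it is unstable. For arbitrary $s\ge3$, the $h$-vectors with $h(s)<s$ already give $2^{s-1}-1$ families with stable normal bundle, by Corollary~\ref{small}.
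\end{example}

\begin{example}
Theorem~\ref{main}(a) can fail for special smooth curves. Take $a=(3,4,4,4)$ and $b=(5,5,5)$, so that $(d,g)=(9,9)$ and $\delta=1$. Choose $\Phi$ general, subject to the condition that its $3\times3$ block of linear forms has rank one at a point $p$. The resulting curve $C$ passes through $p$. It is smooth away from $p$ by Bertini's theorem, and it is smooth at $p$ because $\Phi(p)$ has rank two and the first derivatives of $\Phi$ at $p$ are general. The cubic $f$ containing $C$ is singular at $p$. So the kernel of $df$ has degree at least $\mu-\delta+1=\mu$, and $N_C$ is not stable.
\end{example}

\begin{remark}
The proof of Theorem~\ref{move} uses the ACM hypothesis only through the vanishing of $H^1(\cI_C(s-2))$. It therefore applies to other space curves with this vanishing, whenever (T) can be verified. In codimension three or more, $\Lambda$ is replaced by a bundle of higher rank. We know no analogue of Proposition~\ref{propT} in that setting, and the corresponding problem remains open.
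\end{remark}

\end{document}
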